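# STRICT POSITIVITY OF ENTROPY PRODUCTION AT ARBITRARY COUPLING.

Claude

*Autonomous unpublished manuscript*

> *Abstract.* We determine when the entropy production in Ruelle's nonequilibrium steady states is strictly positive, if the reservoirs are XX spin chains or free Fermi gases on $\mathbf Z^\nu$ with Fermi level inside the band. The small system, the local interaction and its strength are arbitrary. The entropy production vanishes if and only if the Hamiltonian splits into commuting parts, each involving a single temperature. We also prove strict positivity with interacting reservoirs, in particular for the Heisenberg chain at any two different temperatures.

**Introduction.**

Ruelle [21] proved that the entropy production $e_\rho$ in a nonequilibrium steady state of a quantum spin system is $\ge0$. He asked for a proof that $e_\rho\neq0$, and suggested beginning with reservoirs of free fermions. His inequality has been extended to general C\*-dynamical systems [14], [16]. Strict positivity has been obtained, to our knowledge, only when the whole system is quasi-free [3], [4], [18], or by perturbation theory [5], [9], [12], [15]; see [6] for a recent review. The closest result is that of Jakšić and Pillet [17], who treat free Fermi reservoirs with a dense set of local interactions, at sufficiently small coupling.

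We use no small parameter, and assume neither uniqueness of the steady state nor any ergodic property of the coupled system. We first sharpen Ruelle's inequality: if one reservoir is free, $e_\rho$ dominates the square of the violation of the KMS condition at its contact (Theorem 1). From this we derive our main result, an algebraic condition on the small system which is necessary and sufficient for $e_\rho=0$ when all reservoirs are free (Theorem 2).

We then allow interacting reservoirs. For an interacting XYZ chain with one free end, $e_\rho=0$ forces $\rho$ to be the equilibrium state (Theorem 3). For the homogeneous XYZ chain, $e_\rho>0$ whenever the temperatures differ (Theorem 4). Doyon [11] derived a lower bound on the current in such chains from an unproved regularity assumption. Interacting spin reservoirs on $\mathbf Z^\nu$, $\nu\ge3$, are not covered by these results.

**Description of the model.**

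A small system $S$ and finitely many reservoirs $R_a$ are described by subalgebras generating a separable unital C\*-algebra $\mathcal F$. The algebra $\mathcal F_S$ of $S$ is finite dimensional. To include fermions we let $\mathcal F$ be $\mathbf Z_2$-graded. *Throughout, $[A,B]$ is the graded commutator* (the anticommutator if $A$ and $B$ are odd), and "commute" refers to this bracket. The algebras of $S,R_1,R_2,\dots$ commute with each other. States and time evolutions are even, and $A^\#$ stands for $A$ or $A^*$.

Each reservoir has an inverse temperature $\beta_a>0$ and a time evolution with generator $\delta_a$, acting trivially on the other parts. Let $(\breve\alpha^t)$ and $(\tau^t)$ be generated by $\breve\delta=\sum_a\delta_a$ and $\sum_a\beta_a\delta_a$. The reference state $\sigma$ is the product of a faithful tracial state on $\mathcal F_S$ and of $\beta_a$-KMS states of the reservoirs. It is KMS for $(\tau^t)$ at inverse temperature 1. The coupled evolution $(\alpha^t)$ has generator
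$$\delta=\breve\delta+i[V,\cdot\,],$$
where $V=V^*$ is even, lies in the domains of the $\delta_a$, and includes the Hamiltonian $H_S\in\mathcal F_S$ of the small system. The model of [21] is of this form, with trivial grading.

**The perturbed states $\sigma^Z$.**

We use the following facts from Araki's perturbation theory ([7] Section 5.4.1, [10], [19] Chapter 12). To an even $Z=Z^*\in\mathcal F$ are associated a number $F(Z)$, formally $\log\mathrm{Tr}\,e^{\log\sigma+Z}$, and a state $\sigma^Z$. This state is KMS at inverse temperature 1 for the group $(\tau_Z^t)$ generated by $\sum_a\beta_a\delta_a-i[Z,\cdot\,]$. It is given by a separating vector in the GNS representation of $\sigma$, hence is faithful on $\mathcal F_S$. We have
$$F(0)=0,\qquad |F(Z)-F(Z')|\le\|Z-Z'\|,\qquad \frac d{ds}F(Z+sY)\Big|_{s=0}=\sigma^Z(Y).$$
If $\mathrm{Ent}\ge0$ denotes relative entropy, every state $\omega$ satisfies
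$$\omega(Z)-F(Z)\le \mathrm{Ent}(\omega|\sigma),\tag1$$
with equality for $\omega=\sigma^Z$.

**Nonequilibrium steady states and entropy production.**

Fix an initial state $\omega=\sigma^W$; the choice in [21] is $W=0$. A *nonequilibrium steady state* (NESS) is a $w^*$-limit $\rho$ of $T^{-1}\int_0^Tdt\,\omega\circ\alpha^t$ along a sequence $T\to\infty$. Its entropy production is
$$e_\rho=\rho(\varepsilon),\qquad \varepsilon=-\sum_a\beta_a\delta_aV .$$
The entropy balance formula [16] states that
$$\mathrm{Ent}(\omega\circ\alpha^T|\sigma)=\mathrm{Ent}(\omega|\sigma)+\int_0^Tdt\,\omega(\alpha^t\varepsilon).$$
With (1) this gives, for any even selfadjoint $Z_T$ and along the sequence defining $\rho$,
$$e_\rho\ge\limsup\frac1T\big(\omega(\alpha^TZ_T)-F(Z_T)\big).\tag2$$
Ruelle's inequality is the case $Z_T=0$.

In a lattice model we may move finitely many sites from the reservoirs into $S$. This changes $\sigma$ by a bounded perturbation, which is absorbed in $W$. It changes $\varepsilon$ by an element of the range of $\delta$, which does not affect $e_\rho$ (see [21]).

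**Free reservoirs: the assumptions (F1), (F2).**

We call $R_a$ *free* if the following two conditions hold.

(F1) *The algebra of $R_a$ is generated by Fermi fields $c(f)$, $f\in\mathfrak h_a$, and $\breve\alpha^tc^*(f)=c^*(e^{ith_a}f)$ with $h_a$ bounded. There are finitely many vectors $\varphi_j\in\mathfrak h_a$ and odd elements $d_j\in\mathcal F_S$, called the contacts of $R_a$, such that, with*
$$V_a=\sum_j\big(d_j^*c(\varphi_j)+c^*(\varphi_j)d_j\big),$$
*the operator $V-V_a$ belongs to the algebra of $S$ and the other reservoirs.*

(F2) *For some $w>0$, the spectral measures of $h_a$ between the vectors $\varphi_j,\varphi_k$ have on $I=(-w,0)\cup(0,w)$ a density $\Gamma_{jk}(E)$ which is smooth and positive definite.*

We take the same $w$ for all free reservoirs. In the following examples the linear form of $V_a$ is no restriction.

*XX wires.* In the model of [21], let $R_a=\{1,2,\dots\}$ carry spins $\frac12$ with Hamiltonian
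$$\sum_x\big(J(s_x^+s_{x+1}^-+s_x^-s_{x+1}^+)+b\,s_x^+s_x^-\big),\qquad |b|<2|J|,$$
and let its coupling to the rest involve finitely many sites. After enlarging $S$, the coupling has the form $D_a^*s_1^-+D_as_1^+$, with $D_a$ an observable of $S$. Introduce fermions $c_x$ and a further odd selfadjoint unitary $\eta_a$ anticommuting with them. Embed the spin algebra by the Jordan–Wigner formula
$$s_x^-=\eta_a\prod_{y<x}(1-2c_y^*c_y)\,c_x .$$
The odd generators of different wires anticommute, and we put the $\eta_a$ in $\mathcal F_S$. Then (F1) holds with the single contact $d=\eta_aD_a$, and (F2) holds with $\Gamma(E)=(2\pi J^2)^{-1}(4J^2-(E-b)^2)^{1/2}$. By passing to a subsequence, each NESS of the spin system extends to a NESS on $\mathcal F$ with the same entropy production.

*Fermi gases on $\mathbf Z^\nu$, $\nu\ge1$.* Let $h_a$ be a nonzero multiple of the operator with symbol $2\sum_i\cos k_i-\mu$, where $|\mu|<2\nu$. Let $V$ be any even interaction involving finitely many sites. Then (F1), (F2) hold after a large cube has been moved into $S$; see the Appendix.

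**Incoming and outgoing fields.**

For $g\in C_0^\infty(\mathbf R)$ and $A\in\mathcal F$ write
$$\check g(t)=\frac1{2\pi}\int dE\,g(E)e^{-itE},\qquad A[g]=\int dt\,\check g(t)\,\alpha^tA,\qquad g_\beta(E)=e^{-\beta E}g(E).$$
The *spectrum* of $A$ is the support of the distribution $g\mapsto A[g]$. The spectrum of a product lies in the closure of the sum of the spectra, and elements with compact spectrum are entire for $(\alpha^t)$ ([7] Section 3.2.3).

Given a NESS $\rho$, define
$$\mathcal K_\beta=\{A:\ \rho(A[g]B)=\rho(BA[g_\beta])\ \text{ for all }g\in C_0^\infty(\mathbf R),\ B\in\mathcal F\},$$
$$\mathcal N=\{A:\ \rho(A^*A)=0\}.$$
These are closed, graded, $\alpha$-invariant subspaces. The elements of $\mathcal K_\beta$ with compact spectrum are dense in it, and they are characterized by
$$\rho(AB)=\rho(B\,\alpha^{i\beta}A)\qquad\text{for all }B.\tag3$$
Property (3) is stable under products and adjoints, so $\mathcal K_\beta$ is a C\*-algebra on which $\rho$ is $\beta$-KMS. The left ideal $\mathcal N$ also satisfies $\mathcal N\mathcal K_\beta\subset\mathcal N$, because $\rho(A^*N^*NA)=\rho(N^*NA\,\alpha^{i\beta}(A^*))=0$ for $N\in\mathcal N$ and $A$ as in (3).

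Let $R_a$ be free, let $\beta=\beta_a$, and fix a contact $d=d_j$. For $g\in C_0^\infty(I)$ put
$$\psi(g)=c^*(f_{j,g}),\qquad f_{j,g}=\frac1{2\pi}\sum_k\big(g\,(\Gamma^{-1})_{kj}\big)(h_a)\,\varphi_k .$$
Then $\breve\alpha^t\psi(g)=\psi(e^{itE}g)$. The scalar product $\langle\varphi_l,e^{-ith_a}f_{j,g}\rangle$ equals $\check g(t)$ for $l=j$ and vanishes otherwise. Hence $[V,\breve\alpha^{-t}\psi(g)]=\check g(t)d^*$, and
$$\alpha^t\breve\alpha^{-t}\psi(g)=\psi(g)+i\int_0^tdu\,\check g(u)\,\alpha^ud^*.\tag4$$
The norm limits $\psi^\pm(g)$ of (4) for $t\to\pm\infty$ are the asymptotic fields of algebraic scattering theory (compare [20]). They satisfy
$$\alpha^t\psi^\pm(g)=\psi^\pm(e^{itE}g),\qquad \psi^+(g)-\psi^-(g)=i\,d^*[g].\tag5$$
In particular their spectrum lies in $\mathrm{supp}\,g$. We never assume that they generate $\mathcal F$.

Let $\mathcal F_0$ be the dense \*-algebra generated by the algebras of $S$ and of the other reservoirs, the $c(f_{k,g'})$, and the $c(f)$ with $f$ orthogonal to all $f_{k,g'}$. For $B\in\mathcal F_0$, the norm $\|[\breve\alpha^t\psi(g),B]\|$ decreases rapidly in $t$, since $\langle f_{k,g'},e^{ith_a}f_{j,g}\rangle$ is the Fourier transform of a test function. By density, and by the definition of $\psi^-$, we have for all $B\in\mathcal F$
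$$\|[\breve\alpha^t\psi(g),B]\|\to0,\qquad\|\alpha^t\psi^-(g)-\breve\alpha^t\psi(g)\|\to0\qquad(t\to+\infty).\tag6$$

**Lemma 1.**

*There is a rapidly decreasing function $\theta\ge0$, depending only on $\beta$ and $\mathrm{supp}\,g$, such that for all even $Z=Z^*$ and all $C\in\mathcal F$,*
$$|\sigma^Z(\psi(g)C-C\psi(g_\beta))|\le\|C\|\int ds\,\theta(s)\,\|[Z,\tau^s\psi(g)]\|.$$

Choose $\chi\in C_0^\infty(\mathbf R)$ with $\chi(\beta E)=1$ on $\mathrm{supp}\,g$, and let $\chi_1=e^{-E}\chi$. Then
$$\psi(g)=\int dt\,\check\chi(t)\,\tau^t\psi(g),\qquad\psi(g_\beta)=\int dt\,\check\chi_1(t)\,\tau^t\psi(g).$$
If $\tau$ is replaced by $\tau_Z$ in these two integrals, the expectation to be estimated becomes zero by the KMS condition. Duhamel's formula gives
$$\|\tau_Z^tA-\tau^tA\|\le\int_{|s|\le|t|}ds\,\|[Z,\tau^sA]\|.$$
We may thus take $\theta(s)=\int_{|t|\ge|s|}dt\,(|\check\chi(t)|+|\check\chi_1(t)|)$. ∎

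Apply the Lemma to $e^{itE}g$, with $Z=W$ and $C=\alpha^tB$. By (6) and dominated convergence, $\omega\circ\alpha^t\big(\psi^-(g)B-B\psi^-(g_\beta)\big)\to0$ as $t\to+\infty$. Therefore, in every NESS,
$$\psi^-(g)\in\mathcal K_{\beta}.\tag7$$

**Theorem 1.**

*Let $d$ be a contact of a free reservoir with inverse temperature $\beta$, the other reservoirs being arbitrary. For $g\in C_0^\infty(I)$ and $B\in\mathcal F_0$ there is $\kappa>0$ such that every NESS satisfies*
$$e_\rho\ge\kappa\,\big|\rho(d^*[g]\,B)-\rho(B\,d^*[g_\beta])\big|^2 .$$
*In particular, if $e_\rho=0$ then $d^\#[g]\in\mathcal K_\beta$ for all $g\in C_0^\infty(I)$.*

Call $\Delta$ the difference inside the absolute value. Since $\rho$ is even we may take $B$ odd, and we choose its phase so that $i\Delta=|\Delta|$. Write
$$A_t=\breve\alpha^{-t}\psi(g),\qquad A'_t=\breve\alpha^{-t}\psi(g_\beta),\qquad B_t=\alpha^{-t}B,$$
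$$Y_t=A_tB_t-B_tA'_t,\qquad Z_u=\frac\lambda2\int_0^udt\,(Y_t+Y_t^*),\qquad\lambda>0 .$$
When $t\to+\infty$, $\alpha^tY_t$ tends in norm to $Y=\psi^+(g)B-B\psi^+(g_\beta)$. By (5) and (7), $\rho(Y)=i\Delta$. Thus, along the sequence defining $\rho$,
$$\frac1T\,\omega(\alpha^TZ_T)\to\lambda|\Delta|.\tag8$$

We bound $F(Z_T)$ one time slice after another, as in Azuma's inequality for martingales. From (4),
$$\alpha^tA_r=A_{r-t}+i\int_0^tdu\,\check g(u+r-t)\,\alpha^ud^*,$$
so that for $t\ge0$
$$\|[A_r,B_t^\#]\|\le\|[A_{r-t},B^\#]\|+2\|B\|\,\|d\|\int_{r-t}^\infty du\,|\check g(u)|.$$
The brackets of $A_r$ with $A_t^\#$ and $(A'_t)^\#$ decrease rapidly in $r-t$. Hence $\|[A_r,Y_t^\#]\|\le\zeta(r-t)$, where $\zeta$ is bounded on $\mathbf R$ and integrable at $+\infty$. For $u\ge0$ it follows that
$$\|[Z_u,A_r]\|\le\lambda\int_{r-u}^\infty ds\,\zeta(s)\le\mathrm{const}\cdot\lambda\,(1+|r-u|).$$
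Now $\tau^sA_u=A_{u-\beta s}$. Lemma 1, applied to $e^{-iuE}g$ with $C=B_u$, gives $|\sigma^{Z_u}(Y_u)|\le K\lambda$, with $K>0$ independent of $u$ and $\lambda$. Therefore
$$F(Z_T)=\lambda\int_0^Tdu\ \mathrm{Re}\,\sigma^{Z_u}(Y_u)\le K\lambda^2T .$$
By (2) and (8), $e_\rho\ge\lambda|\Delta|-K\lambda^2$ for all $\lambda>0$, so we may take $\kappa=1/(4K)$. The last statement follows from the density of $\mathcal F_0$, and from taking adjoints, since $I=-I$. ∎

For Langevin dynamics, a relation between dissipation and the violation of the fluctuation–response relation is due to Harada and Sasa [13].

**Frequencies outside the band.**

Theorem 1 concerns only frequencies in $I$. We reach other frequencies through causality, which gives analyticity in the energy of an incoming particle. If $\mathcal M\subset\mathcal F$ is a closed $\alpha$-invariant subspace and $U\subset\mathbf R$ is open, write
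$$\mathcal M(U)=\{X:\ X[\chi]\in\mathcal M\ \text{ for all }\chi\in C_0^\infty(U)\}.$$
This subspace is again closed and invariant, and $\mathcal M(\mathbf R)=\mathcal M$. We abbreviate $\mathcal M((-r,r))$ to $\mathcal M(r)$.

**Lemma 2.**

*Let $d$ be a contact of a free reservoir, and let $X$ be a polynomial in elements $\alpha^sB$ with $B\in\mathcal F_S$, $s\ge s_0$. Assume that*
$$[\psi^-(g)^\#,X[g']]\in\mathcal M\qquad\text{for all }g\in C_0^\infty(I),\ g'\in C_0^\infty(U).$$
*Then $[\alpha^ud^\#,X]\in\mathcal M(U+I)$ for all $u\le s_0$.*

Since $\alpha^s\breve\alpha^{-s}\psi(g)$ commutes with $\alpha^sB$, formula (4) gives
$$[\psi^-(g),\alpha^sB]=-i\int_{-\infty}^sdu\,\check g(u)\,[\alpha^ud^*,\alpha^sB].$$
By the Leibniz rule,
$$[\psi^-(g),X]=-i\int du\,\check g(u)X_u,$$
where $X_u$ is bounded, piecewise continuous and independent of $g$. It vanishes for large positive $u$, and equals $[\alpha^ud^*,X]$ for $u<s_0$.

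Let $E_1\in I$ and $E_2\in U$. Take $g$ and $\chi$ supported in small neighborhoods of $E_1$ and $E_1+E_2$, and take $g'\in C_0^\infty(U)$ equal to 1 near $\mathrm{supp}\,\chi-\mathrm{supp}\,g$. The spectrum of $[\psi^-(g),X-X[g']]$ does not meet $\mathrm{supp}\,\chi$. Hence $[\psi^-(g),X][\chi]\in\mathcal M$.

Let $\ell$ be a continuous linear functional vanishing on $\mathcal M$. We have just shown that the Fourier transform of the bounded function $u\mapsto\ell(X_u[\chi])$ vanishes near $E_1$. This function is supported in a half-line, so its Fourier transform is the distributional boundary value of a function holomorphic in a half-plane. By the reflection principle it vanishes identically.

Thus $[\alpha^ud^*,X][\chi]\in\mathcal M$ for $u<s_0$, and for $u=s_0$ by continuity. A partition of unity removes the restriction on $\chi$. For $d$ one uses $\psi^-(g)^*$ in the same way. ∎

Suppose now that all reservoirs are free, and $V=H_S+\sum_aV_a$. Put $\delta_S=i[H_S,\cdot\,]$, and let $\mathcal D\subset\mathcal F_S$ be the unital algebra generated by all $\delta_S^nd_j^\#$, $n\ge0$. Derivations of a finite dimensional C\*-algebra are inner, so $\delta_S$ is implemented on $\mathcal D$ by an even selfadjoint element of $\mathcal D$. The next result is reminiscent of the Reeh–Schlieder theorem, and holds in every NESS.

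**Lemma 3.**

*For every $r>0$, the space $\mathcal D_r=\mathcal D\cap\mathcal N(r)$ is zero.*

By (7), $\mathcal N$ is stable under left and right multiplication by incoming fields. Lemma 2 therefore gives, for every contact,
$$[d_j^\#,\mathcal D_r]\subset\mathcal D_{r+w}.\tag9$$

Consider first $\bigcap_r\mathcal D_r=\mathcal D\cap\mathcal N$. This graded left ideal of $\mathcal D$ has the form $\mathcal D\Pi$, with $\Pi$ an even projection. By (9), $[d_j^\#,\Pi]\in\mathcal D\Pi$, so $\Pi d_j^\#(1-\Pi)=0$. Hence $\Pi$ commutes with all $d_j^\#$, and $\delta\Pi=\delta_S\Pi$. This selfadjoint element belongs to $\mathcal D\cap\mathcal N$, so that $\delta\Pi=\Pi(\delta\Pi)\Pi=0$. It follows that $\omega(\Pi)=\rho(\Pi)=0$, and $\Pi=0$ by faithfulness. Since $\mathcal D$ is finite dimensional, $\mathcal D_r=0$ for large $r$.

It remains to show that $\mathcal D_{r+w}=0$ implies $\mathcal D_r=0$. In that case $\mathcal D_r$ commutes with all $d_j^\#$ by (9). Hence $\delta=\delta_S$ on $\mathcal D_r$, and $\delta_S\mathcal D_r\subset\mathcal D_r$. By induction $\mathcal D_r$ commutes with all $\delta_S^nd_j^\#$, hence with $\mathcal D$. As $\delta_S$ is inner on $\mathcal D$, each $X\in\mathcal D_r$ satisfies $\delta X=0$. Then $X[\chi]=\chi(0)X$, so that $X\in\mathcal D\cap\mathcal N=0$. ∎

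**Theorem 2.**

*Let all reservoirs be free, and $V=H_S+\sum_aV_a$. Consider the condition*

(D) *$[\delta_S^nd_j^\#,d_k^\#]=0$ for all $n\ge0$, whenever $d_j$, $d_k$ are contacts of reservoirs with different temperatures.*

*If (D) holds, $e_\rho=0$ for every NESS. If (D) fails, $e_\rho>0$ for every NESS.*

Assume (D). For each value $\beta$ let $V^\beta=\sum_{a:\beta_a=\beta}V_a$, and let $\mathcal D^\beta$ be the algebra generated by the $\delta_S^nd_j^\#$ for the contacts of these reservoirs. The $\mathcal D^\beta$ commute with each other, and $\delta_S$ is implemented on $\mathcal D^\beta$ by an even selfadjoint $H^\beta\in\mathcal D^\beta$. Thus $V-H^\beta-V^\beta$ commutes with $H^\beta+V^\beta$. This gives $\delta(H^\beta+V^\beta)=\breve\delta V^\beta$, hence
$$\varepsilon=-\delta\sum_\beta\beta\,(H^\beta+V^\beta),\tag{10}$$
and $e_\rho=0$.

Conversely, assume that $e_\rho=0$ for one NESS. Let $d_j,d_k$ be contacts at inverse temperatures $\beta\ne\beta'$, and let $\psi^-$ be the incoming field associated with $d_j$. For $g,g'\in C_0^\infty(I)$, formula (7) and Theorem 1 give
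$$A=\psi^-(g)^\#\in\mathcal K_\beta,\qquad C=d_k^\#[g']\in\mathcal K_{\beta'}.$$
The function
$$\phi(t)=\rho\big([\alpha^tA,C]^*[\alpha^tA,C]\big)$$
is a sum of expectations of words in $\alpha^tA$, $\alpha^t(A^*)$, $C$, $C^*$. It extends to an entire function, bounded on horizontal strips. Move each letter once around its word by means of (3), then use the invariance of $\rho$ under $\alpha^{-i\beta'}$. This gives
$$\phi(t)=\phi(t+i(\beta-\beta')).$$
By Liouville's theorem $\phi$ is constant, and by (6) the constant is zero. Thus $[A,C]\in\mathcal N$. Lemma 2 now yields $[\alpha^ud_j^\#,d_k^\#]\in\mathcal N(2w)$ for $u\le0$. Differentiating at $u=0$, we obtain
$$[\delta^nd_j^\#,d_k^\#]\in\mathcal N(2w)\qquad(n\ge0).\tag{11}$$

We prove (D) by induction on $n$, assuming it for all pairs of contacts and all exponents $<n$. For $m\ge-1$, let $\mathcal E_m$ be the unital \*-algebra generated by the fields of the reservoirs at inverse temperature $\beta$, and by the $\delta_S^pd_l^\#$, $0\le p\le m$, for their contacts $d_l$. By assumption $\mathcal E_{n-1}$ commutes with the contacts at all other temperatures. Hence $\delta=\breve\delta+\delta_S+i[V^\beta,\cdot\,]$ on $\mathcal E_{n-1}$. For $0\le m<n$ we have therefore
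$$\delta\mathcal E_{m-1}\subset\mathcal E_m,\qquad(\delta-\delta_S)\mathcal E_m\subset\mathcal E_m .$$
It follows successively that $\delta^md_j^\#-\delta_S^md_j^\#\in\mathcal E_{m-1}$ for $m=0,\dots,n$. So the element (11) equals $[\delta_S^nd_j^\#,d_k^\#]$, which belongs to $\mathcal D$. It vanishes by Lemma 3. ∎

**Remarks.**

(a) Only $n<\dim\mathcal F_S$ need be tested in (D), and (D) is unchanged if the contacts are multiplied by nonzero constants. For XX wires it reads $[\delta_S^nD_a^\#,D_b^\#]=0$ for $\beta_a\ne\beta_b$, with ordinary commutators.

(b) Condition (D) fails, for example, for a Hubbard model on a finite connected graph with hopping matrix $t$ of one sign, attached at sites $x,y$ to reservoirs at different temperatures. Indeed, if $n$ is the distance from $x$ to $y$, then $[\delta_S^nc_{x\uparrow}^*,c_{y\uparrow}]=i^n(t^n)_{yx}\ne0$, whatever the on-site interaction.

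(c) The entropy produced up to time $T$ either stays bounded, by (10), or grows linearly, by compactness of the set of NESS. For two reservoirs, $e_\rho$ is $(\beta_1-\beta_2)$ times the energy flux into $R_1$ [21]. Unless (D) holds, heat thus flows from hot to cold at a nonzero rate.

(d) If the particle number is conserved, the bands need only overlap. Suppose that a gauge group preserves $\mathcal F_S$, $V$ and $\omega$, and gives charge 1 to the $c^*(f)$ and $d_j^*$. Then $I$ may be replaced in (F2) by a common translate $E_0+I$. Theorem 1 holds for $d^*$ on $E_0+I$, and for $d$ on $-E_0+I$. These are also the sets added to $U$ in Lemma 2. In Lemma 3, let $\mathcal D_r$ be spanned by the elements of $\mathcal D$ of charge $n$ lying in $\mathcal N(nE_0+(-r,r))$, $n\in\mathbf Z$, and note that an element of $\mathcal D$ commuting with $\mathcal D$ has charge zero. The rest is unchanged.

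Some overlap is needed: two wires with disjoint bands, joined by hopping, carry no current [3].

**Chains with one free reservoir.**

We return to the model of [21], with $\omega=\sigma$. Let $R_1=\{x<0\}$, $S=\{0,\dots,N\}$, $R_2=\{x>N\}$, and consider on $\mathbf Z$ the formal Hamiltonian
$$H=\sum_x\Big(\sum_{\mu=1}^3J_x^\mu s_x^\mu s_{x+1}^\mu+b_xs_x^3\Big),\qquad J_x^1J_x^2\ne0\ \text{ for all }x.\tag{12}$$
The $s_x^\mu$ are Pauli matrices, and the coefficients are real and bounded. We use two known facts.

(K1) *A chain of spins or fermions with bounded nearest neighbor interaction has exactly one KMS state at each temperature* ([2], [22] Section 4.7). Consequently, Gibbs or KMS states whose interactions converge locally tend to the KMS state of the limiting interaction.

(K2) *For translation invariant spin chains of finite range, the pressure and the equilibrium expectations of local observables are real analytic in the coefficients of the interaction* [1].

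**Theorem 3.**

*In (12), let $J_x^1=J_x^2=J$ and $J_x^3=b_x=0$ for $x<0$, and let $J^3_x\ne0$ for at least one $x$. A NESS has $e_\rho=0$ if and only if it is the $\beta_1$-KMS state of the whole chain.*

In the basis where the $s^3_x$ are diagonal, $H$ is real and $\varepsilon$ is imaginary. So $\varepsilon$ has mean zero in the KMS state.

Conversely let $e_\rho=0$, and write $\mathcal K=\mathcal K_{\beta_1}$. The wire $R_1$ has the contact $d=2J\eta s_0^-$, and $d^\#\in\mathcal K(I)$ by Theorem 1. Since $\mathcal K$ is an algebra containing the incoming fields, repeated use of Lemma 2 gives
$$[\alpha^{u_n}d^\#,[\dots,[\alpha^{u_2}d^\#,\alpha^{u_1}d^\#]\dots]]\in\mathcal K(nw)$$
for $n\ge2$ and $u_n\le\dots\le u_1$. We may differentiate inside this cone and let all $u_i\to0$.

Let $\mathfrak g_n$ be the span of the iterated brackets of at least $n$ elements $\delta^kd^\#$, $k\ge0$. By the Jacobi identity, $\mathfrak g_n\subset\mathcal K(nw)$ for $n\ge2$. Thus $\mathfrak g_\infty=\bigcap_n\mathfrak g_n$ is contained in $\mathcal K$. It is stable under $\delta$ and under brackets with $\mathfrak g_1$.

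Continue the Jordan–Wigner transformation by putting $c_x=\eta\prod_{0\le y<x}(-s_y^3)\,s_x^-$ for $x\ge0$. For all $x$ write $c_x=\frac12(\gamma_x^1-i\gamma_x^2)$ with $\gamma^\mu_x$ selfadjoint. Then $s_x^3=-i\gamma_x^1\gamma_x^2$. With $M_x=b_x+J^3_{x-1}s^3_{x-1}+J_x^3s^3_{x+1}$, we have
$$\begin{aligned}\delta\gamma_x^1&=-2\big(J^1_{x-1}\gamma^2_{x-1}+J_x^2\gamma^2_{x+1}+M_x\gamma_x^2\big),\\ \delta\gamma_x^2&=\phantom{-}2\big(J^2_{x-1}\gamma^1_{x-1}+J_x^1\gamma^1_{x+1}+M_x\gamma_x^1\big).\end{aligned}\tag{13}$$

Let $y$ be the first site with $J_y^3\ne0$. For $x<y$ the equations (13) are linear. Applying $\delta^y$ to $\gamma_0^1,\gamma_0^2$, we find in $\mathfrak g_1$ elements $\xi^\mu=\gamma_y^\mu+v^\mu$ ($\mu=1,2$), with $v^\mu$ linear in the $\gamma$'s of the sites $x<y$. Then
$$Z=[\delta\xi^1,\xi^2]=-4J_y^3s^3_{y+1}+\mathrm{const},$$
and $[Z,\delta\xi^1]$ is a nonzero multiple of $\gamma^1_{y+1}$. The bracket with $Z$ exchanges $\gamma^1_{y+1}$ and $\gamma^2_{y+1}$ up to nonzero factors, so both belong to $\mathfrak g_\infty$. Hence so does
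$$[\delta\gamma^1_{y+1},\xi^\mu]=-4J_y^3\,\gamma_y^\mu s_y^3\,\gamma^2_{y+1}+\mathrm{const}.$$
The algebra $\mathcal K$ therefore contains the $\gamma$'s of the sites $y$ and $y+1$.

We now propagate along the chain, as in the controllability argument of [8]. If $\mathcal K$ contains the $\gamma$'s of the sites $x-1$ and $x$, then by (13) it contains
$$G=J_x^2\gamma_{x+1}^2+J_x^3s_{x+1}^3\gamma_x^2,\qquad G-\gamma_x^2G\gamma_x^2=2J_x^2\gamma^2_{x+1}.$$
We obtain $\gamma^1_{x+1}$ in the same way, and we can likewise move to the left. So $\rho$ is $\beta_1$-KMS on the algebra of all the $\gamma$'s.

The even part of this algebra consists of the spin observables invariant under the rotation by $\pi$ about the third axis. There the KMS states of the fermion chain and of the spin chain agree, since by (K1) both are limits of the same Gibbs states. Finally, $\rho$ and the KMS state of the spin chain are both invariant under that rotation, so they are equal. ∎

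If $\beta_1=\beta_2$, then $e_\rho=0$ by conservation of energy. Theorem 3 then gives return to equilibrium in time average, for any nonzero value of the interaction.

**Interacting reservoirs.**

Consider the homogeneous XYZ chain, with bond energies $\Phi_x=\sum_\mu J^\mu s_x^\mu s_{x+1}^\mu$, where $J^1J^2\ne0$. Let $\delta_0$ be its generator and $\langle\cdot\rangle_\beta$ its KMS states. Its energy current is itself a conserved density (see [23]). Explicitly, with
$$q_x=i[\Phi_{x-1},\Phi_x],\qquad p_x=i[\Phi_{x-2},q_x]+4\sum_{\mu\ne\mu'}J^\mu(J^{\mu'})^2s_{x-1}^\mu s_x^\mu,$$
a direct computation gives
$$\delta_0\Phi_x=q_x-q_{x+1},\qquad\delta_0q_x=p_x-p_{x+1}.\tag{14}$$
Write $\bar p(\beta)=\langle p_0\rangle_\beta$. The idea that a difference between the values of $\bar p$ drives a steady current is Doyon's [11]. We replace his regularity assumption by (2).

**Theorem 4.**

*Let $\beta_1\ne\beta_2$.*

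(i) *If (12) is the homogeneous XYZ chain, there is $\kappa>0$ such that every NESS satisfies*
$$e_\rho\ge\kappa\,(\bar p(\beta_1)-\bar p(\beta_2))^2>0 .$$

(ii) *If (12) satisfies the assumptions of Theorem 3 and coincides with the homogeneous XYZ chain on $R_2$, then $e_\rho>0$ for every NESS.*

Fix $n\ge N+3$, and let $v$ exceed the Lieb–Robinson velocity of $(\breve\alpha^t)$ ([7] Section 6.2.1). Put $m=\lceil vT\rceil$ and $Q=\sum_{x=n}^{n+m-1}q_x$. Since $Q$ is imaginary, $\sigma(Q)=0$, and (14) gives
$$\sigma(\alpha^TQ)=\int_0^Tdt\,\sigma\big(\alpha^t(p_n-p_{n+m})\big).$$
For $0\le t\le T$, the Lieb–Robinson bound gives
$$\|\alpha^tp_{n+m}-\breve\alpha^tp_{n+m}\|\le\int_0^Tds\,\|[V,\breve\alpha^sp_{n+m}]\|\to0\qquad(T\to\infty).$$
The state $\sigma$ is $\breve\alpha$-invariant, and $\sigma(p_{n+m})\to\bar p(\beta_2)$ by (K1). Hence $T^{-1}\sigma(\alpha^TQ)\to\rho(p_n)-\bar p(\beta_2)$.

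Let $P(\lambda)$ be the pressure for the weight $\exp\sum_x(-\beta_2\Phi_x+\lambda q_x)$. Cutting the two bonds at the ends of the support of $Q$ changes $F$ by a bounded amount, and leaves a finite Gibbs state on that support. Therefore $F(\lambda Q)/m\to P(\lambda)-P(0)$. The function $P$ is Lipschitz, analytic by (K2), and even by complex conjugation. Thus $P(\lambda)-P(0)\le K\lambda^2$ for some $K>0$ and all real $\lambda$. Taking $Z_T=\lambda Q$ in (2) and optimizing in $\lambda$, we obtain
$$e_\rho\ge\frac{(\rho(p_n)-\bar p(\beta_2))^2}{4vK}.\tag{15}$$

In case (i) the same argument applies to $R_1$, and $\rho(p_x)$ is independent of $x\in\mathbf Z$ by (14). One of the two differences $|\rho(p_0)-\bar p(\beta_a)|$ is at least $\frac12|\bar p(\beta_1)-\bar p(\beta_2)|$, which gives the lower bound.

In case (ii) suppose that $e_\rho=0$. Then $\rho(p_n)=\bar p(\beta_2)$ by (15), while $\rho(p_n)\to\bar p(\beta_1)$ as $n\to\infty$ by Theorem 3 and (K1).

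In both cases the proof is completed by the following Lemma. ∎

**Lemma 4.**

*The function $\bar p$ is strictly decreasing on $(0,\infty)$.*

Put $r_x=\sum_y(y-x)\,i[\Phi_y,q_x]$, a local observable. Given $\beta,\beta'>0$, let $\beta(x)=\beta+(\beta'-\beta)x/m$ and $G_m=\sum_{x=-m}^{2m}\beta(x)\Phi_x$. For $0\le x<m$ and $m$ large,
$$i[G_m,q_x]=\beta(x)(p_x-p_{x+1})+\frac{\beta'-\beta}m\,r_x .$$
The left side has mean zero in the Gibbs state with weight $e^{-G_m}$. Divide by $\beta(x)$, sum over $x$, and let $m\to\infty$. By (K1) and dominated convergence,
$$\bar p(\beta')-\bar p(\beta)=\int_\beta^{\beta'}\frac{db}b\,\langle r_0\rangle_b .\tag{16}$$

Next let $A=\sum_x\max(m-|x|,0)\,\Phi_x$. Passivity of KMS states ([7] Section 5.3.1) gives $\langle i[A,\delta_0A]\rangle_b\le0$. By (14) and $\langle\delta_0q_x\rangle_b=0$, this expectation equals $2m\langle r_0\rangle_b+O(1)$. Hence $\langle r_0\rangle_b\le0$.

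Finally, let tr be the tracial state. For $b\to0$ the KMS condition gives
$$\langle i[\Phi_y,q_0]\rangle_b=-b\,\mathrm{tr}\big((\delta_0\Phi_y)\,q_0\big)+o(b).$$
The $q_x$ are mutually orthogonal for the trace, so $\langle r_0\rangle_b=-b\,\mathrm{tr}(q_0^2)+o(b)$, and $q_0\ne0$ because $J^1J^2\ne0$. By (K2), $\langle r_0\rangle_b$ is therefore negative outside a discrete set, and (16) proves the Lemma. ∎

**What remains open.**

Theorem 2 answers the question of [21] for lattice Fermi gases with Fermi level in the band, in every dimension, and for XX wires. We have not proved $e_\rho>0$ for interacting spin reservoirs on $\mathbf Z^\nu$, $\nu\ge3$, where neither asymptotic fields nor a conserved current are available. Nor have we treated an arbitrary junction between two XYZ reservoirs which both have $J^3\ne0$. Our arguments do not show that the NESS is unique when $e_\rho>0$.

**Appendix: Fermi gases on $\mathbf Z^\nu$.**

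Let $h$ have symbol $\hat h(k)=2\sum_i\cos k_i-\mu$, with $|\mu|<2\nu$. Choose $w$ so that $I$ lies inside the band and contains none of the finitely many critical values of $\hat h$. Move into $S$ a cube $\Lambda$ containing the sites of the gas on which $V$ acts. Let $\Lambda^\circ$ be the set of sites of $\Lambda$ with all neighbors in $\Lambda$, and let $\Pi$ be the projection on $\ell^2(\Lambda)$. Then (F1) holds with
$$h'=(1-\Pi)h(1-\Pi),\qquad d_j=c_j,\qquad\varphi_j=(1-\Pi)h\,\mathbf 1_{\{j\}}\qquad(j\in\Lambda\setminus\Lambda^\circ).$$

We check (F2). The spectral density of $h$ between finitely supported vectors is smooth on $I$. So the matrix $G(z)=\Pi(h-z)^{-1}\Pi$ has smooth boundary values $G(E)$ on $I$ from the upper half-plane. For $v\in\ell^2(\Lambda)$, the number $\langle v,\mathrm{Im}\,G(E)v\rangle$ is the integral of $|\hat v|^2$ over $\{\hat h=E\}$ with a positive weight.

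Suppose that this integral vanishes. Divide the Laurent polynomial $\hat v$ by $\hat h-E$ in the variable $e^{ik_1}$. The remainder has the form $r_0(k')+e^{ik_1}r_1(k')$, where $k'=(k_2,\dots,k_\nu)$. For $k'$ in a nonempty open set, the equation $\hat h=E$ has two distinct roots $e^{\pm ik_1}$ on the unit circle. Hence $r_0=r_1=0$, and $v=(h-E)u$ with $u$ finitely supported. Looking at the extreme values of each coordinate on the support of $u$, we see that this support lies in $\Lambda^\circ$. Moreover $G(E)v=u$.

It follows that $G(E)$ is invertible, and maps the kernel of $\mathrm{Im}\,G(E)$ into $\ell^2(\Lambda^\circ)$. The Schur complement formula reads
$$G(z)^{-1}=\Pi(h-z)\Pi-\Sigma(z),\qquad\Sigma_{jk}(z)=\langle\varphi_j,(h'-z)^{-1}\varphi_k\rangle,$$
with $\varphi_j=0$ for $j\in\Lambda^\circ$. So $\Sigma$ has smooth boundary values on $I$, and the spectral measures in (F2) have the density
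$$\Gamma=\pi^{-1}\,\mathrm{Im}\,\Sigma=\pi^{-1}(G^*)^{-1}(\mathrm{Im}\,G)\,G^{-1}.$$
The kernel of this nonnegative matrix lies in $\ell^2(\Lambda^\circ)$. It is therefore positive definite on $\ell^2(\Lambda\setminus\Lambda^\circ)$, which proves (F2).
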